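\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Rcc}{\mathrm{R}^{\mathrm{cc}}}
\newcommand{\noisyR}{\mathrm{noisyR}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\GHD}{\mathsf{GHD}}
\newcommand{\GapMaj}{\mathsf{GapMaj}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{openq}[theorem]{Open question}
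\newtheorem*{question}{Question}

\title{On the Composition of Randomized Communication Complexity\\ with Arbitrary Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a problem $f$ on $n$ bits and a two-party function $g$, the lifting question asks whether the randomized communication complexity $\Rcc(f\circ g)$ is at least the randomized query complexity $\R(f)$. The answer is known to be positive for gadgets $g$ with special structure, such as small discrepancy. Chattopadhyay, Filmus, Koroth, Meir and Pitassi conjectured that hardness alone is enough: $\Rcc(f\circ g)=\Omega(\R(f)\cdot\IC(g))$ whenever the information complexity $\IC(g)$ is at least $c\log n$.

We show that \emph{every} sufficiently hard gadget lifts. Our main results are the following.
\begin{itemize}
\item[1.] For every partial Boolean function $f$ and every $g$ with $\IC(g)\ge c\,n\log n$,
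\[
\Rcc(f\circ g)=\Omega(\noisyR(f)\cdot\IC(g)),
\]
where $\noisyR$ is the noisy query complexity of Ben-David and Blais. In particular, $\Rcc(f\circ g)=\Omega(\R(f)\sqrt{\IC(g)})$.
\item[2.] For every search problem $f$ and every $g$ with $\IC(g)\ge c\,(n/\R(f))\log n$,
\[
\Rcc(f\circ g)=\Omega\big(\R(f)^2\cdot\IC(g)/n\big).
\]
This proves the conjecture, with its logarithmic threshold, for all $f$ with $\R(f)=\Theta(n)$.
\end{itemize}
For search problems in which one player produces the output, the second bound is tight, and its threshold is tight up to the factor $\log n$.

Our starting point is the random-walk simulation of noisy oracles, in the form with additive overhead given by Chakraborty, Kayal, Mittal, Paraashar, Sanyal and Saurabh. We run it inside a communication protocol, on one copy of the gadget at a time.
\end{abstract}
\thispagestyle{empty}
\newpage
\tableofcontents
\newpage

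\section{Introduction}
\label{sec:intro}

Composition is one of the main ways of building hard problems out of simpler ones. In this paper the outer problem is measured by queries and the inner problem by communication. Let $f$ be a Boolean function, or more generally a search problem, on $n$ bits. Let $g$ be a two-party Boolean function, called the \emph{gadget}. In the problem $f\circ g$, Alice holds $x_1,\dots,x_n$, Bob holds $y_1,\dots,y_n$, and they have to solve $f$ on the input
\[
z=(g(x_1,y_1),\dots,g(x_n,y_n)).
\]

The players can run a query algorithm for $f$ and answer each query with a protocol for $g$. This costs about $\R(f)\cdot\Rcc(g)$ bits, up to a logarithmic factor for error reduction. A result in the opposite direction is called a \emph{lifting theorem}~\cite{RM99,GPW20}, and such theorems turn query lower bounds into communication lower bounds. Some assumption on $g$ is necessary. For example, the AND of $n$ equalities is a single equality, which costs $O(1)$ bits. The weakest natural assumption is that $g$ is hard.

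\begin{question}[Lifting question for arbitrary gadgets]
Does $\Rcc(f\circ g)=\Omega(\R(f))$ hold for all $f$ as soon as $g$ is hard enough, whatever its structure? Does the lower bound grow in proportion to the hardness of $g$?
\end{question}

The usual measure of hardness here is the information complexity $\IC(g)$, since it governs the cost of solving many copies of $g$~\cite{BR14,Bra15}. Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP21} conjectured that
\begin{equation}
\label{eq:conj}
\Rcc(f\circ g)=\Omega(\R(f)\cdot\IC(g))\qquad\text{whenever }\IC(g)\ge c\log n .
\end{equation}
Progress has come from restricting either the gadget or the outer function.

On the side of the gadget, G\"o\"os, Pitassi and Watson~\cite{GPW20} proved randomized lifting for the index function. This was extended to inner product and to gadgets of small discrepancy~\cite{CFKMP21,MM22}. These proofs use the fact that $g$ is nearly unbiased on every large rectangle, which is false for many hard functions. For the so-called versatile gadgets, measures weaker than $\R(f)$ are known to lift~\cite{GP18,ABK21}.

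On the side of the outer function, bounds for arbitrary $g$ are known for the identity and parity~\cite{BBCR13,SY25,She26}, for AND~\cite{GJPW18}, and for gap majority~\cite{SY26}. Very recently, Sawettamalya~\cite{Saw26} handled all symmetric functions and proved a general bound in terms of the total influence of $f$. That paper lists the question above as open. It also asks for a bound that is merely polynomial in $\IC(g)$ and the decision tree complexity of $f$, as is known for deterministic protocols~\cite{Iye25}.

Much more is understood when $g$ is also a query problem. There one has $\R(f\circ g)=\Omega(\R(f)\sqrt{\R(g)})$ by Gavinsky, Lee, Santha and Sanyal~\cite{GLSS19}, and $\R(f\circ g)=\Omega(\noisyR(f)\cdot\R(g))$ by Ben-David and Blais~\cite{BB20a}. The measure $\noisyR$ allows queries of any bias $\gamma$ at cost $\gamma^2$. Chakraborty, Kayal, Mittal, Paraashar, Sanyal and Saurabh~\cite{CKMPSS23} showed that all small biases can be simulated by a single bias $1/\sqrt t$, at an additive cost $n/t$. This gives
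\begin{equation}
\label{eq:ckm}
\R(f\circ\GapMaj_t)=O(t\cdot\noisyR(f)+n),
\end{equation}
where $\GapMaj_t$ is the gap majority function on $t$ bits. They deduced that $\R$ composes whenever $\R(f)=\Theta(n)$.

We prove communication versions of all three results, for arbitrary gadgets. They answer the lifting question positively once $\IC(g)\ge c\,n\log n$, and they prove~\eqref{eq:conj} whenever $\R(f)=\Theta(n)$. We do not prove~\eqref{eq:conj} for all $f$. As $\R(f)$ decreases, our threshold on $\IC(g)$ rises above $\log n$ and our bound falls below the product. At the generality in which we work both losses are necessary (Theorem~\ref{thm:tight}).

\section{Our Results and Techniques}
\label{sec:results}

We have two lower bounds, one in terms of $\noisyR(f)$ and one in terms of $\R(f)$ and the arity $n$. Both come from the same simulation theorem. Throughout, $g$ may be partial, and no threshold depends on the length of its inputs. Table~\ref{tab:results} compares our bounds with the closest earlier ones. The bounds for special outer functions in~\cite{SY26,Saw26} lose $O(1)$ per copy of $g$ where we lose $O(\log n)$, so they remain stronger for very easy gadgets.

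\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\small
\begin{tabular}{|l|l|l|l|}
\hline
Outer problem $f$ & Gadget $g$ & Lower bound, up to a constant & Reference\\
\hline\hline
any & $\mathrm{disc}(g)\le n^{-c}$ & $\R(f)\cdot\log(1/\mathrm{disc}(g))$ & \cite{CFKMP21,MM22}\\
total function & any, $\mu$ balanced & $\mathrm{Inf}(f)\cdot\IC_\mu(g)-O(n)$ & \cite{Saw26}\\
\hline
partial function & $\IC(g)\ge c\,n\log n$ & $\noisyR(f)\cdot\IC(g)$ & Theorem~\ref{thm:noisy}\\
any & $\IC(g)\ge c\,\frac{n}{\R(f)}\log n$ & $\R(f)^2\cdot\IC(g)/n$ & Theorem~\ref{thm:square}\\
any, $\R(f)=\Theta(n)$ & $\IC(g)\ge c\log n$ & $\R(f)\cdot\IC(g)$ & Corollary~\ref{cor:full}\\
\hline
\end{tabular}
\caption{Lower bounds on $\Rcc(f\circ g)$. Here $\mathrm{disc}$ is discrepancy and $\mathrm{Inf}$ is total influence.}
\label{tab:results}
\end{table}

\subsection{Lower bound on $\Rcc(f\circ g)$ in terms of $\noisyR(f)$}

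\begin{restatable}{theorem}{NoisyThm}
\label{thm:noisy}
There is a constant $c$ such that for every non-constant partial Boolean function $f$ on $n$ bits and every gadget $g$ with $\IC(g)\ge c\,(n/\noisyR(f))\log n$,
\[
\Rcc(f\circ g)=\Omega(\noisyR(f)\cdot\IC(g)).
\]
\end{restatable}

Since $\noisyR(f)=\Omega(1)$, a gadget with $\IC(g)\ge c\,n\log n$, for a larger constant $c$, works for all $f$ at once. This answers the lifting question.

\begin{restatable}{corollary}{SqrtCor}
\label{cor:sqrt}
There is a constant $c$ such that for every partial Boolean function $f$ on $n$ bits and every gadget $g$ with $\IC(g)\ge c\,n\log n$, we have $\Rcc(f\circ g)=\Omega(\R(f)\sqrt{\IC(g)})$.
\end{restatable}

The factor $\noisyR(f)$ is the one to expect. Take $t\ge n$, and let $g$ be $\GapMaj_t$ composed with inner product on $\Theta(\log t)$ bits. Then $\Rcc(g)=\Theta(t\log t)$ by~\cite{CFKMP21}, and~\eqref{eq:ckm} gives $\Rcc(f\circ g)=O(\noisyR(f)\cdot\Rcc(g))$.

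\subsection{Lower bounds on $\Rcc(f\circ g)$ when $f$ has large randomized query complexity}

Our second bound also covers search problems. The larger $\R(f)$ is, the less it demands of the gadget.

\begin{restatable}{theorem}{SquareThm}
\label{thm:square}
There is a constant $c$ such that for every search problem $f$ on $n$ bits with $\R(f)\ge1$ and every gadget $g$ with $\IC(g)\ge c\,(n/\R(f))\log n$,
\[
\Rcc(f\circ g)=\Omega\left(\frac{\R(f)^2\cdot\IC(g)}{n}\right).
\]
\end{restatable}

Under this hypothesis the bound is always $\Omega(\R(f)\log n)$. For outer problems of full complexity it is exactly~\eqref{eq:conj}.

\begin{corollary}
\label{cor:full}
For every constant $\alpha>0$ there is a constant $c$ such that if $\R(f)\ge\alpha n$ and $\IC(g)\ge c\log n$, then $\Rcc(f\circ g)=\Omega(\R(f)\cdot\IC(g))$.
\end{corollary}

For total functions, a logarithmic threshold already gives a polynomial bound of the kind requested in~\cite{Saw26}. Here $\mathrm s(f)$ is the sensitivity and $\mathrm D(f)$ is the decision tree complexity.

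\begin{restatable}{corollary}{TotalCor}
\label{cor:total}
There is a constant $c$ such that for every total Boolean function $f$ on $n$ bits and every gadget $g$ with $\IC(g)\ge c\log n$, we have $\Rcc(f\circ g)=\Omega(\mathrm s(f)\cdot\IC(g))=\Omega(\mathrm D(f)^{1/6}\cdot\IC(g))$.
\end{restatable}

Our lower bounds hold even if only one player has to produce the output. In that model Theorem~\ref{thm:square} is essentially optimal. The example is adapted from~\cite{GLSS19}. It uses the gap Hamming gadget $\GHD_t$, which satisfies $\IC(\GHD_t)=\Theta(t)$.

\begin{restatable}{theorem}{TightThm}
\label{thm:tight}
For every integer $k$ with $4\sqrt n\le k\le n/12$ there is a search problem $f_k$ on $n$ bits with $\R(f_k)=\Theta(k)$ such that $\Rcc(f_k\circ\GHD_t)=O(k^2t/n)$ for all $t\ge9$.
\end{restatable}

This matches the bound of Theorem~\ref{thm:square}. Moreover, for $t=o(n/k)$ it gives $\Rcc(f_k\circ\GHD_t)=o(\R(f_k))$. So in this range of $k$, the hardness at which all gadgets start to lift is $n/\R(f)$, up to a factor $\log n$.

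\subsection{A simulation theorem for arbitrary gadgets}

\begin{restatable}{theorem}{SimThm}
\label{thm:sim}
There is a constant $c_0$ with the following property. Let $g$ be a gadget, let $H=\IC(g)$, let $C\ge1$ be an integer and let $0<a\le1/4$. Suppose that
\[
H\ \ge\ \frac{c_0}{a}\log\frac{nC(H+1)}{a}.
\]
Then there are distributions $\mu_{+1}$ on $g^{-1}(+1)$ and $\mu_{-1}$ on $g^{-1}(-1)$ such that the following holds for every protocol $\pi$ of length at most $C$ on $\cX^n\times\cY^n$. For $z\in\pmo^n$, draw $(X_i,Y_i)\sim\mu_{z_i}$ independently, and let $\Pi$ be the transcript of $\pi$ on $(X,Y)$. Then there are two algorithms, each of which samples $(X,\Pi)$ exactly for every $z$:
\begin{itemize}
\item[1.] a noisy query algorithm of expected cost at most $2an+c_0C/H$;
\item[2.] a randomized query algorithm making at most $2an+c_0C/(aH)$ queries in expectation.
\end{itemize}
\end{restatable}

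\paragraph*{Ideas behind the proof of Theorem~\ref{thm:sim}}
The main tool is the random-walk simulation of Ben-David and Blais~\cite{BB20a}, as extended in~\cite{CKMPSS23}; a related idea appears in~\cite{BM15}. Suppose that a process gradually reveals information about a hidden bit $z_k$. The posterior of $z_k$ then performs a random walk. One oracle answer of bias $\theta$ can decide in which direction this walk will next move by about $\theta$, and the path up to that moment can be filled in without the oracle. The cost is proportional to the information revealed, plus $\theta^2$ for the last, unfinished stretch. The observation of~\cite{CKMPSS23} is that one can afford a large $\theta$ when $f$ is hard, because the unfinished stretches cost only $\theta^2n$ in total.

In a query algorithm every step concerns one copy of $g$, so the $n$ walks can be run side by side. In a protocol a single bit can depend on all the copies. Our new step is to remove the copies \emph{one at a time}, keeping a valid protocol for the remaining ones. To remove copy $k$, we make $X_k$ public and take $Y_k$ away from Bob. He compensates by running the walk for $z_k$, which he can do because he still holds $Y_{k+1},\dots,Y_n$.

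The catch is that the moments at which Bob calls the oracle depend on these remaining inputs. We therefore treat his calls as messages. Each call leaks a logarithmic amount of information about the later copies, and this leak causes further calls. A large $\theta$ makes calls rare, and a hard gadget makes each leak nearly harmless. The feedback dies out once $\IC(g)$ exceeds about $\theta^{-2}\log n$.

The hardness of $g$ enters through a pair of distributions on which Alice can learn $g$ only in proportion to the information revealed (Theorem~\ref{thm:hard}). We obtain it by combining the scoring-rule minimax argument of~\cite{BB20b} with the one for information in~\cite{Bra15}. The information must be charged under the actual value of $z_k$ alone. For this we use an information odometer~\cite{BW15}, following~\cite{GJPW18}. The division of information among the copies is the embedding of~\cite{BBCR13}.

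\section*{Organization of the paper}

Section~\ref{sec:prelim} fixes definitions and collects the results we quote. Section~\ref{sec:sim} proves Theorem~\ref{thm:sim} from two ingredients, whose proofs are in Appendix~\ref{app:hard} (the hard distributions) and Appendix~\ref{app:walk} (the random walk). Section~\ref{sec:lower} derives the lower bounds and proves Theorem~\ref{thm:tight}. Appendix~\ref{app:ghd} checks the information complexity of $\GHD_t$.

\section{Preliminaries}
\label{sec:prelim}

\textbf{Notation.} We assume $n\ge2$. Inputs of outer problems and values of gadgets are written as $\pm1$. Logarithms are natural. We write $X_{\le k}$ for $(X_1,\dots,X_k)$, and similarly $X_{<k}$, $X_{>k}$ and $X_{\ge k}$. We use $\Ent$ for entropy, $I$ for mutual information, $\KL$ for relative entropy and $\TV$ for total variation distance.

\subsection{Complexity measures}

A \emph{search problem} $f$ assigns a nonempty set of correct outputs to each $z$ in a domain $\Dom(f)\subseteq\pmo^n$. Partial Boolean functions are a special case. The measure $\R(f)$ is the least worst-case number of queries of a randomized algorithm that errs with probability at most $1/3$ on every $z\in\Dom(f)$.

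\begin{defi}[Noisy query complexity~\cite{BB20a}]
A \emph{call} $(i,\gamma)$, where $i\in[n]$ and $\gamma\in[0,1]$, returns a fresh independent bit of mean $\gamma z_i$ and costs $\gamma^2$. For a partial Boolean function $f$, $\noisyR(f)$ is the infimum, over algorithms with error at most $1/3$, of the largest expected cost on any $z\in\Dom(f)$.
\end{defi}

A call with $\gamma=1$ is an ordinary query, so $\noisyR(f)\le\R(f)\le n$. Using worst-case cost instead of expected cost changes $\noisyR$ by a constant factor.

A \emph{gadget} is a map $g:\cX\times\cY\to\{+1,-1,*\}$ on finite sets, and $\Dom(g)=g^{-1}(\pmo)$. The inputs of $f\circ g$ are those for which every $(x_i,y_i)$ lies in $\Dom(g)$ and $z$ lies in $\Dom(f)$.

A \emph{protocol} may use private coins and finitely many public coins, of any distribution. Its \emph{length} is the largest number of bits it sends, and is finite. Its \emph{transcript} $\Pi$ includes the public coins.

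\begin{defi}[Randomized communication complexity]
$\Rcc(f\circ g)$ is the least length of a protocol after which Alice produces a correct output with probability at least $3/4$, on every input.
\end{defi}

This covers protocols whose transcript determines the output. If Bob produces the output, exchange the names of the players. The slack between the errors $1/4$ and $1/3$ is there because search problems do not admit error reduction; it is immaterial for Boolean functions.

\begin{defi}[Information complexity~\cite{BBCR13,Bra15}]
For $(X,Y)\sim\mu$, let $\IC_\mu(\pi)=I(\Pi;X\mid Y)+I(\Pi;Y\mid X)$. Then
\[
\IC(g)=\inf_\pi\max_\mu\IC_\mu(\pi),
\]
where $\mu$ ranges over distributions on $\Dom(g)$, and $\pi$ ranges over protocols whose transcript determines $g$ with error at most $1/3$ on every input in $\Dom(g)$.
\end{defi}

The gadget $\GHD_t$ takes $x,y\in\pmo^t$. It equals the sign of $\langle x,y\rangle$ if $|\langle x,y\rangle|\ge\sqrt t$, and is $*$ otherwise.

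For distributions $P$ and $Q$, the squared Hellinger distance is $h(P,Q)=1-\sum_\omega\sqrt{P(\omega)Q(\omega)}$. It satisfies $h\le\TV\le\sqrt{2h}$ and does not increase under processing. Since $\sqrt h$ is a metric,
\begin{equation}
\label{eq:triangle}
h(P,Q)\le3\big(\TV(P,P')+h(P',Q')+\TV(Q',Q)\big).
\end{equation}

\begin{defi}[Alice's advantage]
Given distributions $\mu_{\pm1}$ on $g^{-1}(\pm1)$, let $d_\mu(\pi)$ be the squared Hellinger distance between the law of $(X,\Pi)$ under $\mu_{+1}$ and its law under $\mu_{-1}$.
\end{defi}

\subsection{Some useful previous results}

The following facts are standard; see~\cite{BBCR13,Bra15}.

\begin{fact}
\label{fact:info}
\begin{itemize}
\item[(a)] $\IC_\mu(\pi)$ is continuous and concave in $\mu$. For a public mixture of protocols it is the corresponding average.
\item[(b)] At a node $v$ of a protocol, let $r_v$ be the law of the next symbol given $v$ and the speaker's input. Let $\bar r_v$ be any \emph{prediction}, that is, a distribution depending only on $v$ and the listener's input. Then $\IC_\mu(\pi)\le\EE\sum_v\KL(r_v\|\bar r_v)$, where the sum is over the nodes visited. Equality holds if $\bar r_v$ is the conditional law of the next symbol under $\mu$, given $v$ and the listener's input.
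\item[(c)] If $U$ and $V'$ are independent given $W$, then $I(U;V\mid W)\le I(U;V\mid W,V')$.
\end{itemize}
\end{fact}

\begin{lemma}[\cite{BB20a,CKMPSS23}]
\label{lem:noisyR}
Every non-constant partial Boolean function $f$ on $n$ bits satisfies $\noisyR(f)=\Omega(1)$ and $\noisyR(f)=\Omega(\R(f)^2/n)$.
\end{lemma}

The next three lemmas are needed only for Theorem~\ref{thm:tight} and the discussion around it.

\begin{lemma}[\cite{BB20a}]
\label{lem:maj}
Let $0<\gamma\le1/3$ and let $\ell\le1/\gamma^2$ be odd. The majority of $\ell$ independent bits of mean $\gamma$ has mean at least $\gamma\sqrt\ell/3$.
\end{lemma}

\begin{lemma}[\cite{HJMR10}]
\label{lem:hjmr}
Suppose Bob knows a distribution $P$ and both players know a distribution $Q$. Using shared randomness, Bob can give Alice a sample from $P$ by sending $O(\KL(P\|Q)+1)$ bits in expectation.
\end{lemma}

\begin{lemma}[\cite{HLPS19}]
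\label{lem:hlps}
Let $\nu_\rho$ be the law of $t$ independent pairs of uniform bits $(X_j,Y_j)$ with $\EE[X_jY_j]=\rho$. For every protocol, the relative entropy of the transcript under $\nu_\rho$ with respect to the transcript under $\nu_0$ is at most $\rho^2I(\Pi;X,Y)$, where the information is measured under $\nu_\rho$.
\end{lemma}

\section{Simulating a protocol by a query algorithm}
\label{sec:sim}

\subsection{Two ingredients}

The first ingredient is the only place where we use the hardness of $g$. Note that its conclusion holds for each value of $s$ separately.

\begin{restatable}{theorem}{HardThm}
\label{thm:hard}
There is a constant $c_1$ with the following property. Let $H=\IC(g)$, and let $T\ge2$ be an integer with $c_1\log T\le H\le T$. Then there are distributions $\mu_{\pm1}$ on $g^{-1}(\pm1)$, with the same marginal on $\cX$, such that for every protocol $\pi$ of length at most $T$ and each $s\in\pmo$,
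\[
d_\mu(\pi)\le\frac{c_1}{H}\left(\IC_{\mu_s}(\pi)+\frac1T\right).
\]
\end{restatable}

The second ingredient is the random-walk simulation. A \emph{dialogue} is a finite tree in which each internal node belongs either to the \emph{speaker} or to the \emph{environment}. A \emph{strategy} for one of them gives, at each of its nodes, a distribution on the children. A participant who uses private coins and remembers them is equivalent to a strategy, obtained by conditioning on the path so far. This strategy does not depend on the other participant.

\begin{restatable}{lemma}{WalkLemma}
\label{lem:walk}
Let $P_{+1}$ and $P_{-1}$ be strategies of the speaker and let $0<\theta<1$. There is a randomized speaker, depending only on $P_{\pm1}$ and $\theta$, who does not know $s\in\pmo$ but may, during his own turns, request independent \emph{weak bits} of mean $\theta s$ or the \emph{exact bit} $s$. For each $s$ and each strategy $E$ of the environment, he has the following properties.
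\begin{itemize}
\item[1.] The leaf reached has the same law as when $P_s$ plays against $E$.
\item[2.] He never requests more than $\lceil\theta^{-2}\rceil$ weak bits and one exact bit.
\item[3.] Let $d$ be the squared Hellinger distance between the laws of the leaf when $P_{+1}$, respectively $P_{-1}$, plays against $E$. He requests at most $1+16d/\theta^2$ weak bits in expectation, and he requests the exact bit with probability at most $32d$.
\end{itemize}
\end{restatable}

We now restate the simulation theorem and prove it in the next three subsections.

\SimThm*

\subsection{Removing one copy of the gadget at a time}

The two algorithms differ only in how they obtain a weak bit for $z_k$.
\begin{itemize}
\item In the \emph{noisy mode}, $\theta=\sqrt a$, and a weak bit is the answer to a call $(k,\theta)$.
\item In the \emph{ordinary mode}, $\theta=a$. With probability $\theta$ a weak bit is the answer to a call $(k,1)$, and otherwise it is a fair coin. Both coins used here are private.
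\end{itemize}
In both modes the exact bit is obtained by a call $(k,1)$. Put
\[
K=\lceil\theta^{-2}\rceil\le 2/a^2,\qquad T=\big\lceil(nC(H+1)/a)^3\big\rceil .
\]
If $c_0$ is large enough, then $c_1\log T\le H\le T$. Let $\mu_{\pm1}$ be given by Theorem~\ref{thm:hard}. Because the marginals on $\cX$ agree, the law of $X=(X_1,\dots,X_n)$ does not depend on $z$.

We may assume that $\pi$ is deterministic, since the algorithms can start by sampling all its coins. We define protocols $\pi_0=\pi,\pi_1,\dots,\pi_n$, none of which depends on $z$. In $\pi_k$, Alice knows $X$, while Bob knows $X_{\le k}$ and $Y_{>k}$ and has private coins. The players walk down the tree of $\pi$, and Alice behaves exactly as in $\pi$. At each of his nodes, before sending his bit, Bob may announce calls to coordinates $i\le k$. The oracle for $z$ answers these calls publicly. The transcript $\Pi_k$ is the sequence of all bits, calls and answers.

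Suppose $\pi_{k-1}$ has been defined. View it as a dialogue in which Bob is the speaker, and Alice and the oracle together form the environment. For each value of $(X_{\le k},Y_{>k})$ and each $s\in\pmo$, let $P_s$ be the following strategy:
\begin{quote}
privately draw $Y_k\sim\mu_s(\,\cdot\mid X_k)$, and then act as Bob does in $\pi_{k-1}$.
\end{quote}
In $\pi_k$, Bob acts as the speaker that Lemma~\ref{lem:walk} provides for this pair $P_{\pm1}$. He serves its requests by calls to coordinate $k$, according to the mode. Alice ignores these calls.

There are at most $K+1$ calls to each coordinate. So every $\Pi_k$ has at most $C+n(K+1)$ entries, each of which can be written with $O(\log n)$ bits. For large $c_0$, the total is less than $T$ bits.

Fix $z\in\pmo^n$ for the rest of the proof. Let $\Pi'_k$ be $\Pi_k$ with the calls to coordinate $k$, and their answers, deleted.

\begin{claim}
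\label{cl:faithful}
$(X,Y_{>k},\Pi'_k)$ has the same law as $(X,Y_{>k},\Pi_{k-1})$.
\end{claim}

\begin{proof}
Condition on $X$ and $Y_{>k}$. The environment of $\pi_{k-1}$ is then a fixed strategy, determined by $X$ and $z_{<k}$. The conditional law of $Y_k$ is $\mu_{z_k}(\,\cdot\mid X_k)$, so in $\pi_{k-1}$ Bob plays $P_{z_k}$. Apply the first part of Lemma~\ref{lem:walk}.
\end{proof}

In $\pi_n$ Bob has no private input. A query algorithm can therefore sample $X$, play both roles, and make the calls itself. By Claim~\ref{cl:faithful} and induction, deleting all calls from $\Pi_n$ leaves an exact sample of $(X,\Pi)$. For the same reason, the calls to coordinate $k$ have the same law in $\pi_n$ as in $\pi_k$. It remains to bound their cost.

\subsection{Charging the calls to information}

Let $N_k$ be the expected number of calls to coordinate $k$. Define a protocol $\tau_k$ for a single input $(X_k,Y_k)$ of $g$, with $z_i$ hard-wired for all $i\ne k$:
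\begin{itemize}
\item The players draw $X_{<k}$ and $Y_{>k}$ publicly, from their marginal distributions.
\item Alice draws $X_{>k}$ privately, from its conditional law given $Y_{>k}$.
\item They run $\pi_{k-1}$. Bob generates the answers to calls with his private coins and sends them. These calls involve only $z_{<k}$.
\end{itemize}
This is an ordinary protocol of length at most $T$. Put $d_k=d_\mu(\tau_k)$ and
\[
\iota_k=\IC_{\mu_{z_k}}(\tau_k)=I(\Pi_{k-1};X_k\mid X_{<k},Y_{\ge k})+I(\Pi_{k-1};Y_k\mid X_{\le k},Y_{>k}).
\]
Theorem~\ref{thm:hard} gives
\begin{equation}
\label{eq:dk}
d_k\le\frac{c_1}{H}\left(\iota_k+\frac1T\right).
\end{equation}

\begin{claim}
\label{cl:requests}
For coordinate $k$, the expected number of weak bits requested is at most $1+16d_k/\theta^2$, and the exact bit is requested with probability at most $32d_k$.
\end{claim}

\begin{proof}
Condition only on $(X_{\le k},Y_{>k})$, and regard $X_{>k}$ as private coins of the environment. The dialogue between $P_s$ and this environment is exactly $\tau_k$ with its input drawn from $\mu_s$. The law of $(X_{\le k},Y_{>k})$ is the same for both values of $s$. Hence $d_k$ is the average of the quantity $d$ of Lemma~\ref{lem:walk} over $(X_{\le k},Y_{>k})$. Average the third part of that lemma.
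\end{proof}

Next we measure the information that $\pi_k$ reveals about the copies that have not yet been removed:
\[
J_k=I(\Pi_k;X_{>k}\mid X_{\le k},Y_{>k})+I(\Pi_k;Y_{>k}\mid X).
\]
We have $J_0\le2C$ and $J_n=0$. Removing a copy lowers this quantity by $\iota_k$, apart from the leak caused by the new calls.

\begin{claim}
\label{cl:potential}
$J_k\le J_{k-1}-\iota_k+2N_k\log(4T^2)+4/T$.
\end{claim}

\begin{proof}
Write $M=\Pi_{k-1}$. Given $(X_{\le k},Y_{>k})$, the variables $Y_k$ and $X_{>k}$ are independent. By the chain rule and Fact~\ref{fact:info}(c),
\begin{align*}
I(M;X_{\ge k}\mid X_{<k},Y_{\ge k})&\ge I(M;X_k\mid X_{<k},Y_{\ge k})+I(M;X_{>k}\mid X_{\le k},Y_{>k}),\\
I(M;Y_{\ge k}\mid X)&\ge I(M;Y_k\mid X_{\le k},Y_{>k})+I(M;Y_{>k}\mid X).
\end{align*}
We add these inequalities and use Claim~\ref{cl:faithful} to replace $M$ by $\Pi'_k$ in the rightmost terms:
\[
J_{k-1}-\iota_k\ \ge\ I(\Pi'_k;X_{>k}\mid X_{\le k},Y_{>k})+I(\Pi'_k;Y_{>k}\mid X)\ \ge\ J_k-2\,\Ent(\Pi_k\mid\Pi'_k).
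\]

Given $\Pi'_k$, the transcript $\Pi_k$ is determined by the list of calls to coordinate $k$. An entry of this list consists of a position, a bias and an answer, so it has at most $4T$ possible values. Give each list with $\ell$ entries the weight $(4T^2)^{-\ell}$. The total weight is at most $\sum_{\ell\ge0}T^{-\ell}\le e^{2/T}$. By Gibbs' inequality, the entropy of the list is at most $N_k\log(4T^2)+2/T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sim}}

\begin{proof}
Let $N=\sum_kN_k$ and $D=\sum_kd_k$; both are finite. Summing Claim~\ref{cl:potential} over $k$ gives
\[
\sum_k\iota_k\le2C+2N\log(4T^2)+4n/T .
\]
Since $T\ge n$ and $C\ge1$, inequality~\eqref{eq:dk} yields $D\le\frac{c_2}{H}(C+N\log T)$ for an absolute constant $c_2$. For large $c_0$, the hypothesis of the theorem gives $c_2\log T/H\le a/96$. Therefore
\begin{equation}
\label{eq:feedback}
D\le\frac{c_2C}{H}+\frac{aN}{96}.
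\end{equation}

\textbf{Noisy mode.} Here $\theta^2=a$ and every request is a call. Claim~\ref{cl:requests} gives $N\le n+48D/a$. Substituting in~\eqref{eq:feedback} and rearranging, we get $48D\le an+96c_2C/H$. The expected cost is at most
\[
a\left(n+\frac{16D}{a}\right)+32D=an+48D\le2an+\frac{96c_2C}{H}.
\]

\textbf{Ordinary mode.} Here $\theta=a$, all calls are ordinary queries, and each request for a weak bit becomes a call with probability $a$. Claim~\ref{cl:requests} gives
\[
N\le a\left(n+\frac{16D}{a^2}\right)+32D\le an+\frac{48D}{a}.
\]
Substituting in~\eqref{eq:feedback}, we get $48D\le a^2n+96c_2C/H$. Hence $N\le2an+96c_2C/(aH)$.

Taking $c_0\ge96c_2$ completes the proof.
\end{proof}

\section{Results about composition of $\Rcc$}
\label{sec:lower}

We first check the hypothesis of Theorem~\ref{thm:sim} in the form needed below.

\begin{lemma}
\label{lem:params}
Suppose that $1\le u=O(n)$, that $1/a=O(u)$, and that $C\le nH$. If $H\ge c\,u\log n$ for a large enough constant $c$, then $H\ge\frac{c_0}{a}\log\frac{nC(H+1)}{a}$.
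\end{lemma}

\begin{proof}
Write $H=vu\log n$ with $v\ge c$. The right-hand side is $O(u\log n+u\log v)=H\cdot O((1+\log v)/v)$.
\end{proof}

\subsection{Proofs of the lower bounds}

In both proofs, let $H=\IC(g)$ and $C=\max\{1,\Rcc(f\circ g)\}$. We may assume $C\le nH$, as otherwise there is nothing to prove. For large $c$, the lower bounds that we obtain on $C$ exceed $1$, so they are lower bounds on $\Rcc(f\circ g)$.

A sample of $(X,\Pi)$ determines Alice's output, once her coins are included in $\Pi$. So each algorithm of Theorem~\ref{thm:sim}, applied to an optimal protocol, solves $f$ with error at most $1/4$.

\NoisyThm*

\begin{proof}
Let $k=\noisyR(f)$ and $a=k/(4n)$. By Lemma~\ref{lem:noisyR}, we can apply Lemma~\ref{lem:params} with $u=n/k$. The first algorithm of Theorem~\ref{thm:sim} shows that $k\le k/2+c_0C/H$. Thus $C\ge kH/(2c_0)$.
\end{proof}

\SquareThm*

\begin{proof}
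Let $k=\R(f)$ and $a=k/(48n)$, and apply Lemma~\ref{lem:params} with $u=n/k$. The second algorithm of Theorem~\ref{thm:sim} makes at most $q=k/24+48c_0nC/(kH)$ queries in expectation. Stop it if it tries to make more than $12q$ queries. By Markov's inequality, the error is then at most $1/4+1/12=1/3$. Hence $k\le12q$, which rearranges to $C\ge k^2H/(1152c_0n)$.
\end{proof}

Corollary~\ref{cor:full} is the case $\R(f)\ge\alpha n$ of this theorem.

\SqrtCor*

\begin{proof}
Assume that $f$ is not constant. The geometric mean of the two bounds in Lemma~\ref{lem:noisyR} gives $\noisyR(f)=\Omega(\R(f)/\sqrt n)$. Apply Theorem~\ref{thm:noisy}, and note that $\IC(g)/\sqrt n\ge\sqrt{\IC(g)}$ when $\IC(g)\ge n$.
\end{proof}

\TotalCor*

\begin{proof}
Assume that $f$ is not constant, and take an input at which it has $\mathrm s(f)$ sensitive bits. Fix all other bits of this input. Since $g$ is not constant, the players can fix the corresponding copies of $g$ accordingly. The restricted function has $\mathrm s(f)$ variables and full sensitivity, so its randomized query complexity is $\Omega(\mathrm s(f))$. Apply Corollary~\ref{cor:full} to it, adding a dummy variable if $\mathrm s(f)=1$. Finally, $\mathrm D(f)=O(\deg(f)^3)$ by~\cite{Mid04}, and $\deg(f)\le\mathrm s(f)^2$ by~\cite{Hua19}.
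\end{proof}

\subsection{Tightness for search problems}

\TightThm*

\begin{proof}
On input $z\in\pmo^n$, the problem $f_k$ asks for any $b\in\pmo^n$ with $\langle b,z\rangle\ge k$. Put $\beta=2k/n\le1/6$. If the products $b_iz_i$ are independent and their means sum to at least $2k$, then by Chebyshev's inequality $b$ is incorrect with probability at most $n/k^2\le1/16$.

Querying $2k$ bits and guessing the others therefore gives $\R(f_k)\le2k$. Conversely, suppose that an algorithm makes at most $k/2$ queries to a uniformly random $z$. The contribution of the unqueried bits to $\langle b,z\rangle$ is symmetric about $0$, so the algorithm succeeds with probability at most $1/2$. Hence $\R(f_k)>k/2$.

For the protocol, it is enough that Alice obtain bits $b_i$ such that the products $b_iz_i$ are independent and have means at least $\beta$. For a public random $j\in[t]$, the bit $x_{ij}y_{ij}z_i$ has mean at least $1/\sqrt t$. There are two cases.
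\begin{itemize}
\item \textbf{Case 1: $\beta>1/\sqrt t$.} Let $\ell$ be the least odd integer with $\ell\ge9\beta^2t$; then $\ell\le t$. In each block the players sample $\ell$ independent positions, and Bob sends his bits in these positions. Alice lets $b_i$ be the majority of the $\ell$ products. By Lemma~\ref{lem:maj} and monotonicity of majority, $b_iz_i$ has mean at least $\beta$. The cost is $n\ell=O(k^2t/n)$.
\item \textbf{Case 2: $\beta\le1/\sqrt t$.} The players sample one position in each block. Let $P$ be the law of a noisy copy of Bob's $n$ sampled bits, with correlation $\rho=\beta\sqrt t$ independently in each bit. Its relative entropy from the uniform distribution is at most $n\rho^2=4k^2t/n$. Bob gives Alice a sample from $P$ using Lemma~\ref{lem:hjmr}. Cutting this off after $O(k^2t/n)$ bits adds at most $1/16$ to the error. Alice multiplies the noisy bits by her own sampled bits. \qedhere
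\end{itemize}
\end{proof}

\section{Conclusion}

We have shown that every gadget of large enough information complexity lifts randomized query complexity. For outer problems of full complexity, logarithmic information complexity is enough and the bound is the conjectured product. Two questions remain.

The obstruction in Theorem~\ref{thm:tight} to using easier gadgets relies on a long output that only Alice learns. It says nothing about Boolean functions.

\begin{openq}
Does Theorem~\ref{thm:noisy} hold for all partial Boolean functions $f$ and all gadgets with $\IC(g)\ge\mathrm{polylog}(n)$?
\end{openq}

The main source of the logarithm in our thresholds is Claim~\ref{cl:potential}, where we pay for the time at which each call is made.

\begin{openq}
Does Corollary~\ref{cor:full} hold whenever $\IC(g)$ exceeds a constant that depends only on $\alpha$?
\end{openq}

\appendix

\section{Hard distributions for an arbitrary gadget}
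\label{app:hard}

We restate the theorem to be proved.

\HardThm*

We first find distributions that are hard when information is charged under their mixture. We then make the marginals equal, and finally show that it is enough to charge either one of the two distributions.

\subsection{A minimax argument}

\begin{lemma}
\label{lem:minimax}
Let $0<\delta\le1/2$ and suppose that $H=\IC(g)\ge10\log(1/\delta)+20$. Then there is a distribution $\nu$ on $\Dom(g)$, giving positive probability to both values of $g$, such that every protocol $\pi$ satisfies
\[
d_\nu(\pi)\le\frac{20}{H}\big(\IC_\nu(\pi)+\delta\big).
\]
Here $d_\nu$ refers to the conditional distributions $\nu_{\pm1}$ of $\nu$ given $g=\pm1$.
\end{lemma}

\begin{proof}
Put $\lambda=20/H\le1$. A \emph{betting protocol} is a protocol together with a real number $w=w(x,\Pi)$ that Alice computes privately at the end. Its \emph{score} on an input $(x,y)\in\Dom(g)$ is
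\[
\sigma(x,y)=\EE\big[1-e^{-g(x,y)w}\big].
\]
We claim that for some $\nu$, every betting protocol $\pi$ satisfies
\begin{equation}
\label{eq:bet}
\EE_\nu\sigma\le\lambda\big(\IC_\nu(\pi)+\delta\big).
\end{equation}

Suppose not. The quantity $\EE_\nu\sigma-\lambda\IC_\nu(\pi)$ is continuous and convex in $\nu$, and is affine under public mixtures of betting protocols, by Fact~\ref{fact:info}(a). By compactness, finitely many betting protocols suffice to violate~\eqref{eq:bet} for all $\nu$. By the minimax theorem, one mixture $\pi$ of them violates it for all $\nu$ simultaneously. In particular, $\sigma(x,y)>\lambda\delta$ on every input, and $\IC_\nu(\pi)\le\EE_\nu\sigma/\lambda$ for every $\nu$.

We turn $\pi$ into a protocol for $g$. The players repeat $\pi$ with fresh coins. Let $W_j$ be the sum of Alice's first $j$ bets. Let $\tau$ be the first $j$ such that $|W_j|\ge2$ or $j=j_0:=\lceil100/(\lambda\delta)\rceil$. After each run Alice says whether to continue. After run $\tau$ she announces the sign of $W_\tau$.

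Fix an input, and write $s=g(x,y)$ and $\sigma=\sigma(x,y)$. Let $Z_j=e^{-sW_j}$. Given the first $j-1$ runs, $Z_j$ has mean $(1-\sigma)Z_{j-1}$. Also, $Z_{j-1}\ge e^{-2}$ for $j\le\tau$. Hence
\[
1-\EE Z_\tau=\sigma\,\EE\sum_{j=1}^{\tau}Z_{j-1}\ge\sigma e^{-2}\,\EE\tau .
\]
This shows that $\EE Z_\tau\le1$ and $\sigma\,\EE\tau\le e^2$. The answer is wrong only if $Z_\tau\ge e^2$ or $\tau=j_0$. By Markov's inequality, the error is at most $e^{-2}+e^2/100<1/3$.

Now draw the input from any distribution on $\Dom(g)$. Given the transcript before run $j$, the information revealed in that run is $\IC_{\nu'}(\pi)\le\EE_{\nu'}\sigma/\lambda$, where $\nu'$ is the current conditional law of the input. By the chain rule, the runs together reveal at most $\EE[\sigma(X,Y)\,\tau]/\lambda\le e^2/\lambda$. Alice's announcements reveal at most their joint entropy, which is at most $\log(2j_0)$. Therefore
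\[
H\le\frac{e^2}{20}H+\log\frac{12H}{\delta}\le0.37H+0.3H+0.1H,
\]
which is a contradiction. This proves the claim.

Let $\nu$ satisfy~\eqref{eq:bet}, and let $\omega=\Pr_\nu[g=+1]$. For a fixed protocol $\pi$, we optimize the bet separately for each pair $(x,\Pi)$. This gives
\[
\sup_w\EE_\nu\sigma=1-2\sum_{x,\Pi}\sqrt{\Pr[x,\Pi,g=+1]\cdot\Pr[x,\Pi,g=-1]} .
\]
For the empty protocol this is at most $\lambda\delta<1$, so $0<\omega<1$. For general $\pi$ it equals $1-2\sqrt{\omega(1-\omega)}\,(1-d_\nu(\pi))$, which is at least $d_\nu(\pi)$.
\end{proof}

\subsection{Making the marginals equal}

For the rest of this appendix, $H$ and $T$ are as in Theorem~\ref{thm:hard}. By taking $c_1$ large we may assume that $T$ is large. Apply Lemma~\ref{lem:minimax} with $\delta=T^{-22}$. Let $\eta$ be the total variation distance between the marginals of $\nu_{+1}$ and $\nu_{-1}$ on $\cX$. The empty protocol shows that $\eta\le\sqrt{2\delta}\le T^{-10}$. Define
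\[
\mu_s(x,y)=\frac{\min\{\nu_{+1}(x),\nu_{-1}(x)\}}{1-\eta}\cdot\nu_s(y\mid x).
\]
Then $\mu_s$ is supported on $g^{-1}(s)$, the two marginals on $\cX$ agree, and $\TV(\mu_s,\nu_s)\le\eta$. We write $\EE_s$ for expectation under $\mu_s$.

Consider a protocol $\pi'$ with any choice of predictions. Let $\kappa(x,y)$ be the expectation of $\sum_v\KL(r_v\|\bar r_v)$ on the input $(x,y)$, and suppose that $\kappa\le T^3$ everywhere. By Fact~\ref{fact:info}(b),
\[
\IC_\nu(\pi')\le\EE_\nu\kappa\le\EE_{+1}\kappa+\EE_{-1}\kappa+2\eta T^3 .
\]
By~\eqref{eq:triangle}, $d_\mu(\pi')\le3d_\nu(\pi')+6\eta$. Using Lemma~\ref{lem:minimax} and $H\le T$, we conclude that
\begin{equation}
\label{eq:twosided}
d_\mu(\pi')\le\frac{60}{H}\left(\EE_{+1}\kappa+\EE_{-1}\kappa+T^{-2}\right).
\end{equation}

\subsection{Charging only one of the two distributions}

We will stop the protocol at a rate proportional to the information it reveals, as measured by the predictions for $\mu_s$. If the stopped protocol were much more expensive under $\mu_{-s}$ than under $\mu_s$, the stopping event would reveal $g$ too cheaply. The test that triggers the stop is a discrete form of the one in~\cite{BW15}.

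Let $M\ge2$ be an integer. For $\alpha\in\{0,\dots,M\}$, let $\Delta_\alpha$ be the triangular distribution
\[
\Delta_\alpha(\xi)=\frac{\max\{M-|\xi-\alpha|,\,0\}}{M^2}\qquad(\xi\in\{-M,\dots,2M\}).
\]
Let $\Delta'_\alpha$ be the distribution on the same set that is proportional to $\Delta_\alpha+M^{-3}$.

\begin{lemma}
\label{lem:audit}
Let $\alpha,\beta\in\{0,\dots,M\}$ and $j=|\alpha-\beta|$. If $\xi\sim\Delta_\alpha$, then $\Pr[\,|\xi-\beta|\ge M\,]=j(j+1)/(2M^2)$. Moreover,
\[
\KL(\Delta_\alpha\|\Delta'_\beta)=O\big((j^2+1)M^{-2}\log M\big).
\]
\end{lemma}

\begin{proof}
The probability is $(1+2+\dots+j)/M^2$. For the second statement, let $P=\Delta_\alpha$ and $Q=\Delta_\beta+M^{-3}$. Since $\log Z\le Z-1$ for the normalizing constant $Z$ of $Q$, the relative entropy is at most $\sum_\xi\psi(\xi)$, where $\psi=P\log(P/Q)-P+Q$. Note that $\psi\le(P-Q)^2/Q$ and $|P-Q|\le(j+1)/M^2$. We split the points into three groups.
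\begin{itemize}
\item For each $\ell$ with $j<\ell\le M$, at most two points have $\Delta_\beta(\xi)=\ell/M^2$. Each of them has $\psi\le(j+1)^2/(\ell M^2)$.
\item At most $3j$ further points lie in the support of $\Delta_\alpha$ or $\Delta_\beta$. At these points $P,Q=O((j+1)/M^2)$ and $P/Q\le M^2$, so $\psi=O((j+1)M^{-2}\log M)$.
\item All other points have $\psi=M^{-3}$.
\end{itemize}
Summing gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Fix $s$ and a protocol $\pi$ of length at most $T$. Let $\bar r_v$ be the predictions for which Fact~\ref{fact:info}(b) holds with equality under $\mu_s$, extended arbitrarily where they are undefined. Write $\iota=\IC_{\mu_s}(\pi)$.

\medskip\noindent\textbf{Step 1: smoothing.}
As in~\cite{BBCR13}, replace each bit of $\pi$ by a block of $\ell$ independent noisy copies, each correct with probability $2/3$. The players continue at the child given by the majority of the block. Choose an odd $\ell=O(\log T)$ for which the majority is wrong with probability at most $T^{-6}$. The new protocol $\hat\pi$ has length at most $T\ell\le T^2$. On every input, its decoded transcript is within total variation distance $T^{-5}$ of the transcript of $\pi$.

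At a node $u$ of $\hat\pi$, let $p_u$ be the probability that the next bit is $+1$, given $u$ and the speaker's input. Let $q_u$ be the same probability, computed as if the hidden bit of the current block had been drawn from $\bar r_v$. The listener knows $q_u$, and both $p_u$ and $q_u$ lie in $[1/3,2/3]$. By Pinsker's inequality, the chain rule and data processing, the expected sum of $(p_u-q_u)^2$ over the block for node $v$ is at most $\min\{\ell,\KL(r_v\|\bar r_v)\}$. Hence
\begin{equation}
\label{eq:smooth}
\EE_s\sum_u(p_u-q_u)^2\le\iota+T\ell\cdot T^{-5}\le\iota+T^{-3}.
\end{equation}

\medskip\noindent\textbf{Step 2: audits.}
Let $M=T^3$, and let $B\ge\log M$ be a parameter to be fixed below. Define $\pi'$ by running $\hat\pi$ and, before each bit, performing an \emph{audit} with public probability $1/B$. In an audit at $u$, put $\alpha=\lfloor Mp_u\rfloor$ and $\beta=\lfloor Mq_u\rfloor$. The speaker sends $\xi\sim\Delta_\alpha$. The listener replies ``halt'' if $|\xi-\beta|\ge M$, in which case $\pi'$ ends. Otherwise he replies ``continue''. Audits have no other effect on the run.

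Let $\varepsilon_u=(\alpha-\beta)^2/M^2$. Each of $\varepsilon_u$ and $(p_u-q_u)^2$ is at most twice the other plus $2M^{-2}$. By Lemma~\ref{lem:audit}, a run that arrives at $u$ halts there with probability between $\varepsilon_u/(2B)$ and $\varepsilon_u/B$. For $r\in\pmo$, let $\rho_r$ be the probability of halting under $\mu_r$. Summing over the nodes $u$ at which the run arrives,
\begin{equation}
\label{eq:halt}
B\rho_r\le\EE_r\sum_u\varepsilon_u\le2B\rho_r .
\end{equation}
Together with~\eqref{eq:smooth}, this gives
\begin{equation}
\label{eq:rhos}
\rho_s=O\big((\iota+T^{-3})/B\big).
\end{equation}

\medskip\noindent\textbf{Step 3: the information of $\pi'$.}
We specify predictions for the three kinds of symbols sent at a node $u$.
\begin{itemize}
\item The bit of $\hat\pi$ is predicted by $q_u$. This costs at most $(p_u-q_u)^2/(q_u(1-q_u))=O(\varepsilon_u+M^{-2})$.
\item The message $\xi$ is predicted by $\Delta'_\beta$. By Lemma~\ref{lem:audit}, this costs $O((\varepsilon_u+M^{-2})\log M)$.
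\item The reply is predicted to be ``halt'' with probability $M^{-2}$. In expectation this costs at most $2\varepsilon_u\log M+2M^{-2}$.
\end{itemize}
The last two costs are incurred only with probability $1/B\le1/\log M$. So each node contributes $O(\varepsilon_u+M^{-2})$ in expectation. Consequently $\kappa\le T^3$ on every input, and by~\eqref{eq:halt}, $\EE_r\kappa=O(B\rho_r+T^{-4})$ for both values of $r$. Now~\eqref{eq:twosided} gives
\[
d_\mu(\pi')\le\frac{c_3}{H}\big(B(\rho_{+1}+\rho_{-1})+T^{-2}\big),
\]
where $c_3$ is an absolute constant that does not depend on $B$. Set $B=H/(8c_3)$, which is at least $\log M$ when $c_1$ is large. Then
\begin{equation}
\label{eq:upper}
d_\mu(\pi')\le\frac{\rho_{+1}+\rho_{-1}}{8}+\frac{c_3}{HT^2}.
\end{equation}

\medskip\noindent\textbf{Step 4: comparing the two sides.}
The transcript of $\pi'$ shows whether it halted, so
\[
d_\mu(\pi')\ge\tfrac12\big(\sqrt{\rho_{-s}}-\sqrt{\rho_s}\big)^2\ge\frac{\rho_{-s}}{4}-\frac{\rho_s}{2}.
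\]
Combined with~\eqref{eq:upper}, this yields $\rho_{-s}\le5\rho_s+8c_3/(HT^2)$. By~\eqref{eq:rhos} and~\eqref{eq:upper}, each of $\rho_{+1}$, $\rho_{-1}$ and $d_\mu(\pi')$ is therefore $O((\iota+T^{-2})/H)$.

Finally, decode the transcript of $\pi'$ whenever it does not halt. Under $\mu_r$, the pair consisting of $X$ and the decoded transcript is within total variation distance $\rho_r+T^{-5}$ of the pair $(X,\Pi)$ for $\pi$. By~\eqref{eq:triangle} and data processing,
\[
d_\mu(\pi)\le3\big(d_\mu(\pi')+\rho_{+1}+\rho_{-1}+2T^{-5}\big)=O\left(\frac{\iota+1/T}{H}\right). \qedhere
\]
\end{proof}

\section{Information complexity of gap Hamming}
\label{app:ghd}

It is known that $\IC(\GHD_t)=\Theta(t)$~\cite{KLLRX15}. Our definition allows only distributions supported on the promise, so we give a short derivation in this form.

\begin{lemma}
For all large $t$, $\IC(\GHD_t)=\Theta(t)$.
\end{lemma}

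\begin{proof}
The upper bound is trivial. For the lower bound, let $\pi$ compute $\GHD_t$ with error $1/3$. Let $A$ be a large constant, and let $\rho=\pm A/\sqrt t$. By Hoeffding's inequality, under $\nu_\rho$ the value of $\GHD_t$ is the sign of $\rho$ except with probability at most $\epsilon=e^{-(A-1)^2/2}$. So the transcripts for the two signs are at total variation distance at least $1/3-2\epsilon$. For one of the signs, the transcript is then at constant distance from the transcript under $\nu_0$. By Pinsker's inequality and Lemma~\ref{lem:hlps}, $I(\Pi;X,Y)=\Omega(t/A^2)$ for this sign.

Next, $I(\Pi;X,Y)-\IC_{\nu_\rho}(\pi)=I(X;Y)-I(X;Y\mid\Pi)\le A^2$. Let $\nu'$ be $\nu_\rho$ conditioned on the promise. Conditioning each information term on the indicator of the promise gives $\IC_{\nu_\rho}(\pi)\le\IC_{\nu'}(\pi)+2\epsilon t+2$. Hence
\[
\IC_{\nu'}(\pi)\ge\Omega(t/A^2)-2\epsilon t-A^2-2,
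\]
which is $\Omega(t)$ if $A$ is large enough.
\end{proof}

\section{Proof of Lemma~\ref{lem:walk}}
\label{app:walk}

We recall the statement.

\WalkLemma*

The construction follows the random-walk simulation of~\cite{BB20a,CKMPSS23}. There the walk has steps of equal size. Here one move of the speaker can change the posterior by any amount, so we first cut each move into smaller pieces.

\begin{proof}
We may assume that the speaker's nodes are binary. Indeed, he can make a larger choice through a sequence of binary choices, and reveal it only when it is complete. Put $K=\lceil\theta^{-2}\rceil$.

For a node $v$, let $\beta_s(v)$ be the product of the speaker's probabilities under $P_s$ along the path to $v$. Let $\bar\beta=(\beta_{+1}+\beta_{-1})/2$. We ignore nodes with $\bar\beta(v)=0$, and for the others define $m(v)\in[-1,1]$ by
\[
\beta_s(v)=\bar\beta(v)\,(1+s\,m(v))\qquad(s\in\pmo).
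\]
Thus $m(v)$ is the posterior mean of a uniformly random $s$. The \emph{neutral strategy} moves from $v$ to a child $v'$ with probability $\bar\beta(v')/\bar\beta(v)$. We write $\bar\EE$ for expectation when it plays against $E$. In that play, $m$ is a martingale that starts at $0$ and is unchanged by moves of the environment. If $m_*$ denotes its value at the leaf, then $1-d=\bar\EE\sqrt{1-m_*^2}$. Hence
\begin{equation}
\label{eq:var}
\bar\EE\,m_*^2\le2d .
\end{equation}

\medskip\noindent\textbf{Refining the neutral strategy.}
The speaker keeps a number $m$, which equals $m(v)$ whenever the play arrives at a node $v$. He may also have an open \emph{window}, which is an interval around $m$. A window opened at the value $m^\circ$ has the two endpoints
\[
e_b=\frac{m^\circ+b\gamma}{1+b\gamma m^\circ}\qquad(b\in\pmo).
\]
The window is \emph{weak}, with $\gamma=\theta$, if $|m^\circ|<1/2$ and fewer than $K$ windows have been opened before. Otherwise it is \emph{exact}, with $\gamma=1$; in that case it is $[-1,1]$.

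Consider a node of the speaker. If it has only one child of positive weight, or if its two children have the same value of $m$, he picks a child by the neutral strategy. Otherwise the children have values $m_0<m_1$, and $m$ lies strictly between them. He then repeats the following \emph{elementary move} until he has played a child.
\begin{itemize}
\item[1.] If no window is open, open one at the current value of $m$.
\item[2.] Intersect the window with $[m_0,m_1]$. Move $m$ to a random endpoint of the intersection, with probabilities that preserve its mean.
\item[3.] If $m$ is now an endpoint of the window, close the window. If $m\in\{m_0,m_1\}$, play the corresponding child.
\end{itemize}
Once an exact window closes we have $|m|=1$, and $m$ never changes again. So there are at most $K$ weak windows and one exact window. Every elementary move closes a window or plays a child, so the process is finite. It preserves the mean of $m$, and therefore plays each child with its neutral probability. We continue to write $\bar\EE$ for this refined process.

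\medskip\noindent\textbf{The actual speaker.}
When a window is opened, the actual speaker requests a bit $b$ of mean $\gamma s$. This is a weak bit for a weak window and the exact bit for an exact window, so property~2 holds. Let $\lambda_b$ be the affine function that equals $1$ at $e_b$ and $0$ at $e_{-b}$. While this window is open, he multiplies the neutral probability of each elementary move $m\to m'$ by $\lambda_b(m')/\lambda_b(m)$. The results are again probabilities, because $\lambda_b$ is affine and nonnegative on the window. None of this uses $s$ or $E$.

Direct calculation gives
\[
\lambda_b(m^\circ)=\frac{1+b\gamma m^\circ}{2}
\qquad\text{and}\qquad
1+se_b=\frac{(1+sm^\circ)(1+sb\gamma)}{1+b\gamma m^\circ}.
\]
Since $\Pr[b]=(1+sb\gamma)/2$, it follows that $\Pr[b]/\lambda_b(m^\circ)=(1+se_b)/(1+sm^\circ)$.

Consider any sequence of moves that starts when a window is opened at $m^\circ$ and ends at a value $m$, no later than the closing of that window. The tilts telescope, so its actual probability is its neutral probability times
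\[
\sum_b\Pr[b]\,\frac{\lambda_b(m)}{\lambda_b(m^\circ)}
=\frac{\sum_b\lambda_b(m)(1+se_b)}{1+sm^\circ}
=\frac{1+sm}{1+sm^\circ}.
\]
Different windows use independent bits, and $m$ does not change between windows. Multiplying over the windows, we find that every complete refined history has actual probability equal to its neutral probability times $1+sm_*$. Summing over the histories that end at a given leaf proves property~1. It also shows that the actual expectation of a nonnegative quantity is at most twice its neutral expectation.

\medskip\noindent\textbf{Counting the requests.}
Let $L$ be the number of weak windows that are closed. Over each of them, $m$ changes by
\[
|e_b-m^\circ|=\frac{\theta\,(1-(m^\circ)^2)}{1+b\theta m^\circ}\ge\frac\theta2 .
\]
In the neutral process, the changes of $m$ over successive windows are martingale differences. Hence $\bar\EE\,m_*^2\ge(\theta^2/4)\,\bar\EE L$, and~\eqref{eq:var} gives $\bar\EE L\le8d/\theta^2$. At most $L+1$ weak bits are requested, so their actual expected number is at most $1+16d/\theta^2$.

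An exact window is opened only if $|m|$ reaches $1/2$ or $L$ reaches $K$. In the neutral process, the first event has probability at most $8d$, by~\eqref{eq:var} and Doob's inequality. The second has probability at most $8d$, by Markov's inequality. So the actual probability of requesting the exact bit is at most $32d$. This proves property~3.
\end{proof}

\end{document}
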